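\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Theo}[Prop]{Theorem}
\newtheorem{Def}[Prop]{Definition}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Conj}[Prop]{Conjecture}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\qp}{\mathbb Q_p}
\newcommand{\zp}{\mathbb Z_p}
\newcommand{\fp}{\mathbb F_p}
\newcommand{\qpbar}{\bar{\mathbb Q}_p}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Lb}{\mathbf L}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\tr}{\operatorname{tr}}
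\newcommand{\rank}{\operatorname{rank}}
\numberwithin{equation}{section}
\title{Mordell--Weil groups of modular Jacobians of prime power level over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a totally real field, of any degree and any Galois group, in which a prime $p\leq7$ splits completely. We prove that the abelian variety attached to a newform of weight $2$, level $p^n$ and root number $+1$ has finitely many $F$-rational points, apart from $O(p^{n/2})$ exceptions among $\asymp p^n$ forms. This is the even half of the minimalist conjecture for $J_0(p^n)$ over $F$, with a square-root error term. For larger $p$ we treat the forms which are Eisenstein modulo $p$, and obtain for every totally real field a positive proportion of forms of rank zero. The results follow from a bound on Bloch--Kato Selmer groups of Artin twists, valid in every even weight. The bound comes from the weak Leopoldt theorem on the reducible locus of a universal deformation ring, and is carried to classical points of arbitrary reduction type by the quadratic form on local Galois cohomology.
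\end{abstract}

\tableofcontents

\section{Introduction}
Let $p$ be a prime and $F$ a totally real number field. For a newform $f\in S_2(\Gamma_0(p^n))$, let $w(f)$ be its root number and $A_f$ the corresponding simple quotient of $J_0(p^n)$. Conjugate newforms are counted separately, so that there are $\asymp p^n$ newforms of level $p^n$. Asymptotically half of them have $w(f)=+1$. Our first result concerns this half.

\begin{Theo}\label{TheoIntro}
Suppose that the following conditions hold.
\begin{enumerate}
\item\label{small} The prime $p$ is at most $7$.
\item\label{local} Either $p$ splits completely in $F$, or $n$ is even and $p$ is unramified in $F$ with all residue degrees at most $2$.
\end{enumerate}
Then $A_f(F)$ is finite for all but $O_F(p^{n/2})$ newforms $f\in S_2(\Gamma_0(p^n))$ with $w(f)=+1$. The number of Galois orbits of exceptions is bounded independently of $n$.
\end{Theo}

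Condition \ref{small} ensures that every newform of $p$-power level is residually reducible at $p$. It can be replaced by a hypothesis on the residual representation, see theorem \ref{TheoMain}. Condition \ref{local} ensures that the local cohomology above $p$ is a sum of quadratic planes, and that no root number forces points over $F$. The field $F$ need not be Galois, and its Galois closure need not be solvable. There is no restriction on the type of $f$ at $p$.

\subsection{Ranks of modular Jacobians over number fields}
\subsubsection{Historical introduction}
\paragraph{Over the rationals}
B.~Mazur proved that the Eisenstein quotient of $J_0(N)$, for $N$ prime, has finitely many rational points \cite{Ma1}. It is expected since the work of A.~Brumer \cite{Br} that almost every $A_f$ has the smallest rank compatible with its root number. Mollified moments give positive proportions of non-vanishing central values, in prime level \cite{KM,IS} and in prime power level \cite{BF}. For level one and growing weight, proportion one is obtained by a $2$-adic method in the recent preprint \cite{Pr}.

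\paragraph{Over a fixed number field}
The same expectation can be formulated for every Artin twist. We record it for the levels considered here.

\begin{Conj}[Minimalist conjecture]\label{ConjMin}
Let $\tau$ be an irreducible Artin representation of $G_\Q$. For a proportion tending to $1$ of the newforms $f\in S_2(\Gamma_0(p^n))$, the multiplicity of $\tau$ in the $f$-component of $A_f(\bar\Q)\otimes\mathbb C$ is $1$ if $\tau$ is self-dual and $w(f\otimes\tau)=-1$, and is $0$ otherwise.
\end{Conj}

Theorem \ref{TheoIntro} is the case of this conjecture in which $w(f)=+1$ and $\tau$ occurs in $\Ind_F^\Q1$. The usual approach to such a statement has two steps: one shows that $L(f\otimes\tau,1)\neq0$, and one applies an Euler system. The second step is available for characters \cite{Ka} and for many odd two-dimensional $\tau$ \cite{BDR}. The first concerns $L$-functions of degree $2\dim\tau$, and is out of reach of moment methods when $\dim\tau$ is large. The theorems on Diophantine stability of \cite{MR,FN} go in another direction, since there the abelian variety is fixed and an abelian extension varies. We know of no earlier density-one result for a fixed non-solvable totally real field.

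\subsubsection{The main theorems}
Newforms will have even weight $k\geq2$ and trivial character, and their coefficients are viewed in $\qpbar$. Let $V_f$ be the two-dimensional $\qpbar$-representation of $G_\Q$ on which the arithmetic Frobenius $\Fr_\ell$ has trace $a_\ell(f)\ell^{1-k/2}$. Its determinant is the cyclotomic character $\cyc$. Let $\omega$ denote both the reduction of $\cyc$ modulo $p$ and its Teichm\"uller lift.

\begin{Def}
Let $a$ be an even integer, taken modulo $p-1$. A newform of $p$-power level has \emph{class $a$} if the semisimplified reduction of $V_f$ is $\omega^a\oplus\omega^{1-a}$. The class $a$ is \emph{regular} if the $\omega^{2a}$- and $\omega^{2-2a}$-eigenspaces of the $p$-part of the class group of $\Q(\zeta_p)$ are zero.
\end{Def}

The class $0$ is regular for every $p$, by Herbrand's theorem and the reflection theorem \cite{Wa}. Every class is regular if $p$ satisfies Vandiver's conjecture.

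Let $\tau$ be an Artin representation of $G_\Q$ over $\qpbar$. We write $d$ for its dimension, $d^\pm$ for the dimensions of the eigenspaces of complex conjugation, and
\[
h(f,\tau)=\dim H^1_{\mathrm f}(\Q,V_f\otimes\tau)
\]
for the dimension of the Bloch--Kato Selmer group. For each character $\eta:G_{\qp}\to\{\pm1\}$, fix an \emph{even} character $\chi_\eta:G_\Q\to\{\pm1\}$ restricting to $\eta$, with $\chi_1=1$. We say that $\tau$ is \emph{quadratic at $p$} if $\tau|G_{\qp}\simeq\bigoplus_\eta\eta^{\oplus m_\eta}$. In that case we put
\[
e(f,\tau)=\sum_\eta m_\eta\,h(f,\chi_\eta).
\]

\begin{Theo}\label{TheoMain}
Let $p$ be any prime, $a$ a regular class and $\tau$ an Artin representation which is quadratic at $p$. There is a set $\Ecal$ of newforms of class $a$ with the following properties.
\begin{enumerate}
\item\label{bound} If $f\notin\Ecal$ has class $a$, then $h(f,\chi_\eta)\leq1$ for all $\eta$, and
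\[
h(f,\tau)\leq\min\bigl(d^-+e(f,\tau),\ d^++d-e(f,\tau)\bigr).
\]
If $\tau$ is orthogonal, then $h(f,\tau)\equiv d^-+e(f,\tau)\pmod2$.
\item\label{sign} If moreover $f$ has weight $2$, then $(-1)^{h(f,\chi_\eta)}=w(f\otimes\chi_\eta)$ for all $\eta$.
\item\label{level} The set $\Ecal$ contains $O(p^{n/2})$ forms of weight $2$ and level dividing $p^n$.
\item\label{weight} For fixed $n$, the number of forms in $\Ecal$ of weight $k$ and level dividing $p^n$ is bounded independently of $k$.
\end{enumerate}
\end{Theo}

In particular $h(f,\tau)=0$ when $\tau$ is totally even and $e(f,\tau)=0$, and when $\tau$ is totally odd and $e(f,\tau)=d$. Since every number field has completely split primes, the first corollary below applies to all totally real fields.

\begin{Cor}\label{CorAll}
Let $F$ be totally real and let $p\geq5$ split completely in $F$.
\begin{enumerate}
\item Among the abelian varieties $A_f$ with $f$ of level $p^n$, class $0$ and root number $+1$, the number of those for which $A_f(F)$ is infinite is bounded independently of $n$.
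\item There is $c>0$ such that, for all large even $n$, the new part of $J_0(p^n)$ has a quotient of dimension at least $c\dim J_0(p^n)$ with finitely many $F$-rational points.
\end{enumerate}
\end{Cor}

\begin{Cor}\label{CorSignature}
Let $F$ be a number field of any signature in which $p\leq7$ splits completely. Then
\[
\rank J_0(p^n)(F)\leq\tfrac12[F:\Q]\dim J_0(p^n)+O_F(p^{n/2}).
\]
If $F$ is a CM field with real subfield $F^+$, then $A_f(F)$ and $A_f(F^+)$ have the same rank for all but $O_F(p^{n/2})$ newforms of level $p^n$ with $w(f)=-1$.
\end{Cor}

\begin{Cor}\label{CorWeight}
Let $F$ be a totally real field in which one of $2,3,5,7$ splits completely, and let $p$ be such a prime. In each weight $k$, all but $O_F(1)$ eigenforms $f$ of level one with $L(f,k/2)\neq0$ satisfy $H^1_{\mathrm f}(F,V_f)=0$.
\end{Cor}

We do not prove conjecture \ref{ConjMin} in full. We say nothing about residually irreducible forms, or about $\tau$ which are not quadratic at $p$. When the bound of theorem \ref{TheoMain} exceeds $1$, it is weaker than the conjecture. Our conclusions concern Selmer and Mordell--Weil groups, not $L$-values.

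\subsection{Outline of the proof}
The newforms of a regular class are points of one deformation ring $R\simeq\zp[[X_1,X_2]]$. Its spectrum also contains a line of reducible representations. On that line the cohomology of every Artin twist is known, by Iwasawa's weak Leopoldt theorem.

The Bloch--Kato local condition does not vary algebraically on $\operatorname{Spec}R$. However, $H^1(\qp,V_f\otimes\eta)$ is a hyperbolic plane, and $H^1_{\mathrm f}$ is one of its two isotropic lines. Both lines extend over an open set, because the image of global cohomology supplies one of them. Semicontinuity then bounds the Selmer group of every form outside a divisor. To count the forms on a divisor, we first use Sen theory to show that there are boundedly many in each weight. It follows that the divisor cuts out a torsion quotient of completed homology, which gives the bound $O(p^{n/2})$.

Several of these ideas have precedents. Descent at Eisenstein primes goes back to \cite{Ma1,GV}. There one reduces modulo $p$, so that class numbers or $\mu$-invariants intervene, whereas we work at the generic point of the reducible line. Universal deformation rings are used to reach forms of arbitrary reduction type in the work of K.~Nakamura \cite{Na} and of O.~Fouquet and X.~Wan \cite{FW} on the main conjecture. Semicontinuity of Selmer ranks is studied in \cite{Be}. The two isotropic lines are the subject of the local sign decomposition of Burungale, Kobayashi, Nakamura and Ota \cite{BKNO}, of which we need only an elementary generic substitute. Counting automorphic forms by torsion Iwasawa modules is the method of F.~Calegari and M.~Emerton \cite{CE}; see \cite{Fu} for the weight aspect.

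\subsubsection*{Notations}
For a finite set $S$ of primes, $G_S$ is the Galois group of the maximal extension of $\Q$ unramified outside $S\cup\{\infty\}$. We put $G=G_{\{p\}}$ and fix a complex conjugation $c\in G$. Let $\Q_\infty$ be the cyclotomic $\zp$-extension, $\Lambda=\zp[[\operatorname{Gal}(\Q_\infty/\Q)]]$, and $\kappa:G\to\Lambda^\times$ the tautological character. We fix a regular class $a$ and put
\[
\kappa_1=\omega^a\kappa,\qquad\kappa_2=\cyc\kappa_1^{-1}.
\]
Thus $\kappa_1$ is even and $\kappa_2$ is odd. The valuation $v$ of $\qpbar$ satisfies $v(p)=1$.

\section{Generalities on Eisenstein deformation rings}
The following proposition is essentially known, see \cite{Bo} for odd $p$ and \cite{Ch} for $p=2$.

\begin{Prop}\label{PropFamily}
There are a ring $R=\zp[[X_1,X_2]]$ and a continuous representation $\rho:G\to\GL_2(R)$ of determinant $\cyc$ with the following properties.
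\begin{enumerate}
\item There are primes $\ell_i\neq p$ and integers $\alpha_i$ such that $X_i=\tr\rho(\Fr_{\ell_i})-\alpha_i$ for $i=1,2$.
\item For every newform $f$ of class $a$, there is a unique continuous homomorphism $x_f:R\to\qpbar$ such that $x_f\circ\rho\simeq V_f$.
\item There is a local homomorphism $\pi:R\to\Lambda$ such that $\pi\circ\rho$ is an extension of $\kappa_2$ by the subrepresentation $\kappa_1$.
\end{enumerate}
\end{Prop}

\begin{proof}
Suppose that $p$ is odd. Since $\Q(\zeta_p)$ has a single prime above $p$, Kummer theory identifies $H^2(G,\fp(\omega^i))$ with the $\omega^{1-i}$-eigenspace of its class group modulo $p$. This is zero for $i=0$, and for $i=\pm(2a-1)$ by regularity. By the Euler characteristic formula, $H^1(G,\fp(\omega^{2a-1}))$ is a line. Hence there is a unique non-split extension $\bar\rho$ of $\omega^{1-a}$ by $\omega^a$ up to isomorphism, and its endomorphisms are scalar.

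Let $(R,\rho)$ be its universal deformation with determinant $\cyc$ \cite{Ma2}. The constituents of $\operatorname{ad}^0\bar\rho$ are $1$ and $\omega^{\pm(2a-1)}$. So its $H^2$ vanishes, its $H^1$ has dimension $2$, and $R$ is a power series ring in two variables.

Consider a deformation to $\fp[\epsilon]$ with constant trace. Write its entries as $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ in a basis in which $c$ acts as $\operatorname{diag}(1,-1)$. Then $A(g)$ and $D(g)$ are $(\tr g\pm\tr cg)/2$, so $A=\omega^a$ and $D=\omega^{1-a}$. Therefore $B(g)C(g')=A(gg')-A(g)A(g')=0$. Some $B(g)$ is a unit, so $C=0$. The extension class is then a unit multiple of that of $\bar\rho$, and the deformation is trivial. Thus traces span the relative cotangent space of $R$, and (1) follows from Chebotarev's theorem.

By Ribet's lemma \cite[Proposition 2.1]{Ri}, the irreducible representation $V_f$ has a lattice whose reduction is a non-split extension of $\omega^{1-a}$ by $\omega^a$. This reduction is a scalar extension of $\bar\rho$, which gives $x_f$. Uniqueness follows from (1). Finally, the vanishing of $H^2(G,\fp(\omega^{2a-1}))$ implies by d\'evissage that the class of $\bar\rho$ lifts to $H^1(G,\Lambda(\kappa_1\kappa_2^{-1}))$. This gives (3).

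Suppose that $p=2$. The maximal pro-$2$ quotient of $G$ is the free pro-$2$ product of $\langle c\rangle$ and $\Z_2$ \cite{Mar}. We may choose the generator $\sigma$ of the second factor with $\cyc(\sigma)=5$. Put $R=\Z_2[[X,Y]]$ and
\[
\rho(\sigma)=\begin{pmatrix}0&-5\\1&X\end{pmatrix},\qquad
\rho(c)=\begin{pmatrix}-1&Y\\0&1\end{pmatrix}.
\]
These matrices generate a pro-$2$ group, so they define $\rho$. As $\tr\rho(\sigma)=X$ and $\tr\rho(\sigma c)=X+Y$, Chebotarev's theorem gives (1) after a change of variables. The image of $V_f$ is a pro-$2$ group. Being irreducible, $V_f$ is determined by its determinant and the traces of $c,\sigma,\sigma c$, which gives (2). For (3), put $\gamma=\kappa(\sigma)$, $\pi(X)=\gamma+5\gamma^{-1}$ and $\pi(Y)=-10\gamma^{-1}$. The vector $(-5\gamma^{-1},1)$ is fixed by $c$ and multiplied by $\gamma$ under $\sigma$.
\end{proof}

\section{Selmer groups over deformation rings}
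Fix $\tau$ as in theorem \ref{TheoMain}. Realize it, with its symmetric form if it is orthogonal, over a finite extension of $\qp$ with ring of integers $\Ocal$. Let $S$ be a finite set containing $p$ and the primes ramified in $\tau$ or in some $\chi_\eta$. Put $B=R\otimes\Ocal$ and $\Kcal=\operatorname{Frac}(\Lambda\otimes\Ocal)$. Let $T$ be $B^2$ with the action $\rho$, and extend $\pi$ to a map $B\to\Kcal$.

Cohomology with coefficients in a localization means the localization of continuous cohomology. After inverting $p$, the complexes computing the cohomology of $G_S$ and of $G_{\Q_\ell}$ in a free module are perfect and commute with specialization. They satisfy local duality, Poitou--Tate duality and the Euler characteristic formulas \cite[Chapters 4, 5]{Ne1}. For $p=2$, one applies the global statements over $\Q(i)$ and takes invariants.

\subsection{The Eisenstein line}
\begin{Lem}\label{LemIwasawa}
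Let $\tau'$ be an Artin representation of $G_S$ defined over $\Ocal$, and view $\kappa_i\tau'=\kappa_i\otimes\tau'$ as a representation over $\Kcal$.
\begin{enumerate}
\item The group $H^j(\Q_\ell,\kappa_i\tau')$ vanishes unless $(\ell,j)=(p,1)$, in which case it has dimension $\dim\tau'$.
\item The group $H^j(G_S,\kappa_i\tau')$ vanishes for $j\neq1$. For $j=1$, its dimension is $d^-(\tau')$ if $i=1$ and $d^+(\tau')$ if $i=2$.
\item The map $H^1(G_S,\kappa_i\tau')\to H^1(\qp,\kappa_i\tau')$ is injective.
\end{enumerate}
\end{Lem}

\begin{proof}
No prime splits completely in $\Q_\infty$, so all local and global $H^0$ vanish. The Tate dual of $\kappa_i\tau'$ is $\kappa_{3-i}\tau'^\vee$. Local duality and the local Euler characteristic formula give (1).

Let $L$ be a finite Galois extension of $\Q$, unramified outside $S\cup\{\infty\}$, which contains $\mu_{2p}$ and trivializes $\tau'$. The weak Leopoldt conjecture is a theorem for the cyclotomic $\zp$-extension of $L$ \cite[(10.3.25)]{NSW}. Equivalently, the second Iwasawa cohomology group of $\zp(1)$ along this extension is a torsion module. Twisting and restricting to $L$, we obtain $H^2(G_S,\kappa_i\tau')=0$. The global Euler characteristic formula now gives (2), since $\kappa_1$ is even and $\kappa_2$ is odd.

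By (1), the kernel in (3) consists of everywhere locally trivial classes. By Poitou--Tate duality it is dual to a subspace of $H^2(G_S,\kappa_{3-i}\tau'^\vee)=0$.
\end{proof}

Put $V=T\otimes_B\Kcal$. By the lemma, the only non-zero cohomology groups of $V\otimes\tau'$ are those in the following commutative diagram. Its rows are exact and its vertical arrows are injective.
\begin{equation}\label{Diagram}
\begin{array}{ccccccccc}
0&\to&H^1(G_S,\kappa_1\tau')&\to&H^1(G_S,V\otimes\tau')&\to&H^1(G_S,\kappa_2\tau')&\to&0\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&H^1(\qp,\kappa_1\tau')&\to&H^1(\qp,V\otimes\tau')&\to&H^1(\qp,\kappa_2\tau')&\to&0
\end{array}
\end{equation}

\subsection{Isotropic lines}
A perfect complex whose fibre at a point is concentrated in one degree is, near that point, a free module placed in that degree. We may therefore choose $t\in pB$ with $\pi(t)\neq0$ such that the following holds over $B[1/t]$, for $\tau'=\tau$ and for each $\tau'=\chi_\eta$. The cohomology of $T\otimes\tau'$ vanishes at every $\ell\in S\setminus\{p\}$. Its cohomology for $G_S$ and for $G_{\qp}$ is concentrated in degree $1$, where it is free of rank $\dim\tau'$ and $2\dim\tau'$ respectively. Localization at $p$ is a split injection. These modules then commute with specialization. We work over $B[1/t]$ and allow ourselves to multiply $t$ by further elements outside $\ker\pi$.

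Put $H_\eta=H^1(\qp,T\otimes\eta)$. The cup product attached to the alternating pairing $T\times T\to B(1)$ is a symmetric form on $H_\eta$, perfect by local duality. Let $L^1_\eta\subset H_\eta$ be the image of $H^1(G_S,T\otimes\chi_\eta)$. It is a direct summand of rank one. It is isotropic by the global reciprocity law, as the other local terms vanish. Since $2$ is invertible, it has a unique isotropic complement $L^0_\eta$. At every point, the fibres of $L_\eta^0$ and $L_\eta^1$ are the only two isotropic lines in the fibre of $H_\eta$.

Write $\tau|G_{\qp}=\bigoplus_\eta\eta\otimes U_\eta$ with $\dim U_\eta=m_\eta$. Then
\[
H^1(\qp,T\otimes\tau)=\Lb^0\oplus\Lb^1,\qquad\Lb^j=\bigoplus_\eta L_\eta^j\otimes U_\eta.
\]
Let $\Gcal$ be the image of $H^1(G_S,T\otimes\tau)$ in this module. A subscript $x$ denotes the fibre at a homomorphism $x$ from $B[1/t]$ to a field.

\begin{Prop}\label{PropGeneric}
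One can choose $t$ so that, for every $x$,
\[
\dim(\Gcal_x\cap\Lb^0_x)\leq d^-,\qquad\dim(\Gcal_x\cap\Lb^1_x)\leq d^+.
\]
If $\tau$ is orthogonal, the first dimension is congruent to $d^-$ modulo $2$.
\end{Prop}

\begin{proof}
We first take $x=\pi$. The line $H^1(\qp,\kappa_1\eta)$ is isotropic, because $\kappa_1$ is an isotropic subrepresentation of $V$. As $\chi_\eta$ is even, $H^1(G_S,\kappa_1\chi_\eta)$ vanishes. By \eqref{Diagram}, the line $L^1_{\eta,\pi}$ therefore maps injectively to $H^1(\qp,\kappa_2\eta)$, and so differs from $H^1(\qp,\kappa_1\eta)$. Hence
\[
L^0_{\eta,\pi}=H^1(\qp,\kappa_1\eta),\qquad\Lb^0_\pi=H^1(\qp,\kappa_1\tau).
\]
The injectivity of the right-hand arrow of \eqref{Diagram} now shows that $\Gcal_\pi\cap\Lb^0_\pi=H^1(G_S,\kappa_1\tau)$, which has dimension $d^-$. The subspace $\Gcal_\pi\cap\Lb^1_\pi$ of $\Gcal_\pi$ meets this one trivially, so it has dimension at most $d-d^-=d^+$.

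In general, $\Gcal_x\cap\Lb^j_x$ is the kernel of the fibre of the projection $\Gcal\to\Lb^{1-j}$. For each $j$, invert a minor of this projection of the largest size which is non-zero at $\pi$. This gives both inequalities at every $x$.

If $\tau$ is orthogonal, $\Gcal$ and $\Lb^0$ are maximal isotropic direct summands of a perfect quadratic module over the domain $B[1/t]$. The parity of the dimension of their intersection is then independent of $x$ \cite{Mu}.
\end{proof}

\subsection{Classical points}
\begin{Prop}\label{PropClassical}
There is a non-zero $t\in R$ such that assertions \ref{bound} and \ref{sign} of theorem \ref{TheoMain} hold for every $f$ of class $a$ with $x_f(t)\neq0$.
\end{Prop}

\begin{proof}
Replace the element of proposition \ref{PropGeneric} by its norm to $R$. If $x_f(t)\neq0$, then $x_f$ extends $\Ocal$-linearly to a point $x$ as above. The representation $V_f\otimes\eta$ is de Rham and isomorphic to its Tate dual. So $H^1_{\mathrm f}(\qp,V_f\otimes\eta)$ is its own orthogonal complement \cite[Proposition 3.8]{BK}. It is therefore $L^{s_\eta}_{\eta,x}$ for some $s_\eta\in\{0,1\}$.

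There is no local cohomology at the other primes of $S$. Consequently
\[
h(f,\chi_\eta)=\dim(L^1_{\eta,x}\cap L^{s_\eta}_{\eta,x})=s_\eta,
\]
and
\[
h(f,\tau)=\dim(\Gcal_x\cap\Lb),\qquad\Lb=\bigoplus_\eta L^{s_\eta}_{\eta,x}\otimes U_\eta.
\]
The subspaces $\Lb\cap\Lb^0_x$ and $\Lb\cap\Lb^1_x$ have codimension $e(f,\tau)$ and $d-e(f,\tau)$ in $\Lb$. The inequality in assertion \ref{bound} thus follows from proposition \ref{PropGeneric}. If $\tau$ is orthogonal, $\Lb$ is maximal isotropic, and it lies in the same family as $\Lb^0_x$ exactly when $e(f,\tau)$ is even. This gives the congruence.

For assertion \ref{sign}, we use a theorem of J.~Nekov\'a\v{r} \cite[Theorem 1.4]{Ne2}: if $g$ is a newform of weight $2$ and trivial character without complex multiplication, then $(-1)^{h(g,1)}=w(g)$. We apply it to $g=f\otimes\chi_\eta$, so we must exclude the forms $f$ with complex multiplication. At most two imaginary quadratic fields are unramified outside $p$. Choose an inert prime $\ell$ for each, and multiply $t$ by $\tr\rho(\Fr_\ell)$. This element is non-zero, since its image $\kappa_1(\Fr_\ell)+\kappa_2(\Fr_\ell)$ under $\pi$ is non-zero.
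\end{proof}

\section{Counting classical points}
\subsection{Modular curves}
For $m\geq2$, let $K_m$ be the image of $1+p^mM_2(\zp)$ in $\PGL_2(\zp)$. It is a uniform pro-$p$ group of dimension $3$, so $\Omega=\zp[[K_2]]$ is a noetherian domain. Let $Y_m$ be the open modular curve for $\PGL_2$ of level $K_m\prod_{\ell\neq p}\PGL_2(\Z_\ell)$, and $\bar Y_m$ its compactification. It has at most four connected components, and $Y_m\to Y_2$ is a Galois covering with group $K_2/K_m$.

For even $k\geq2$, put $W_k=\operatorname{Sym}^{k-2}\zp^2\otimes\det^{1-k/2}$. The group $K_2$ acts trivially on $W_k/p$ and irreducibly on $W_k[1/p]$. We also write $W_k$ for the associated local system on $Y_m$. Let $\pi_{f,p}$ be the component at $p$ of the automorphic representation of $f$. By the Eichler--Shimura isomorphism,
\begin{equation}\label{EqES}
H^1(Y_m,W_k\otimes\qpbar)\simeq\mathrm{Eis}\oplus\bigoplus_f\bigl(\pi_{f,p}^{K_m}\bigr)^{\oplus2}.
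\end{equation}
Here $f$ runs over the newforms of weight $k$ and $p$-power level, and the double coset operator $T_\ell$ acts on the summand of $f$ by $a_\ell(f)\ell^{1-k/2}$. The dimension of $\mathrm{Eis}$ is at most the number of cusps. By uniform admissibility, $\dim\pi_{f,p}^{K_m}$ is bounded above in terms of $p$ and $m$.

\begin{Lem}\label{LemKirillov}
If the level of $f$ divides $p^{2m}$, then $\dim\pi_{f,p}^{K_m}\geq(p-1)p^{m-1}$.
\end{Lem}

\begin{proof}
Use the Kirillov model for an additive character $\psi$ with kernel $\zp$. The new vector $\xi$ is a non-zero constant on $\zp^\times$. Its translate $\xi'(y)=\xi(p^my)$ by $\operatorname{diag}(p^m,1)$ is fixed by $K_m$. As $K_m$ is normal in $\PGL_2(\zp)$, so are the unipotent translates $\psi(by)\xi'(y)$ for $b\in\zp$. Their span contains the restriction of $\xi'$ to each coset of $\zp$ in $p^{-m}\zp^\times$. These restrictions are non-zero and have disjoint supports.
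\end{proof}

The completed homology $\tilde H_1=\varprojlim_mH_1(Y_m,\zp)$ is a finitely generated $\Omega$-module. There is a Hecke-equivariant isomorphism
\begin{equation}\label{EqEmerton}
H^1(Y_m,W_k[1/p])\simeq\Hom_{\zp[[K_m]]}(\tilde H_1,W_k[1/p]).
\end{equation}
Indeed, by the spectral sequence of \cite{Em,CE}, the kernel and cokernel of the natural map lie in the first and second cohomology of $K_m$ with coefficients in $W_k[1/p]$ tensored with a finite-dimensional smooth representation. These groups vanish by Lazard's comparison with $\mathfrak{sl}_2$-cohomology and Whitehead's lemmas.

\subsection{Points of growing weight on a divisor}
\begin{Prop}\label{PropWeight}
Let $t\in R$ be non-zero and let $m\geq2$. The number of newforms $f$ of class $a$ and weight $k$ such that $\pi_{f,p}^{K_m}\neq0$ and $x_f(t)=0$ is bounded independently of $k$.
\end{Prop}

\begin{proof}
We begin with a congruence of the kind found by K.~Hatada \cite{Hat}. There is a Hecke-equivariant injection
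\[
H^1(Y_m,W_k)/p\hookrightarrow H^1(Y_m,W_k/p)=H^1(Y_m,\fp)\otimes W_k/p.
\]
Let $C=\dim H^1(Y_m,\fp)$, and let $P_i\in\Z[Z]$ be a monic lift of the characteristic polynomial of $T_{\ell_i}-\alpha_i$ on this space. The injection shows that $v(P_i(x_f(X_i)))\geq1$. Modulo $p$ we have $P_i=Z^jQ$ with $j\leq C$ and $Q(0)\neq0$. Since $v(x_f(X_i))>0$, it follows that $v(x_f(X_i))\geq1/C$. Thus all the points $x_f$ under consideration lie in one closed bidisc $\mathbb D$, whatever their weight.

By Sen's theory in families \cite{Sen}, the characteristic polynomial of the Sen operator of $\rho|G_{\qp}$ has coefficients in $\Ocal(\mathbb D)$. Let $\Delta$ be its discriminant. The Hodge--Tate weights of $V_f$ are $k/2$ and $1-k/2$, so $\Delta(x_f)=(k-1)^2$.

The zero locus of $t$ in $\mathbb D$ has finitely many irreducible components, each of dimension at most $1$. It suffices to treat one component $\mathcal Z$ of dimension $1$, with its reduced structure. By Noether normalization, the domain $\Ocal(\mathcal Z)$ is free of some finite rank $r$ over the principal ideal domain $\qp\langle z\rangle$. If $\Delta$ is equal on $\mathcal Z$ to a constant in $\zp$, then only one weight occurs on $\mathcal Z$, and hence only finitely many of our forms.

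Otherwise the norm $N_s\in\qp\langle z\rangle$ of $\Delta-s$ is non-zero for every $s\in\zp$. It depends continuously on $s$, so its Weierstrass degree is locally constant. By compactness this degree is at most some $C'$ on all of $\zp$. The equation $\Delta=s$ then has at most $rC'$ solutions in $\mathcal Z(\qpbar)$. Distinct newforms of weight $k$ give distinct points, so the proposition follows.
\end{proof}

\subsection{Points of growing level on a divisor}
\begin{Lem}\label{LemTorsion}
Let $N$ be a finitely generated $\Omega$-module. If the dimension of $\Hom_\Omega(N,W_k[1/p])$ is bounded independently of $k$, then $N$ is torsion.
\end{Lem}

\begin{proof}
Suppose that $N$ is not torsion. Then there is a linear map $\varphi:N\to\Omega$ whose image contains some $b\neq0$. Each $w\in W_k[1/p]$ defines a homomorphism $y\mapsto\varphi(y)w$, which is non-zero if $bw\neq0$. Hence the rank of $b$ on $W_k[1/p]$ is at most a constant $C$.

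Since $\Omega$ is noetherian, $\Omega b\Omega$ is generated as a left ideal by finitely many elements $by_1,\dots,by_r$. The subspace of $W_k[1/p]$ killed by $\Omega b\Omega$ is stable under $\Omega$ and has codimension at most $rC$. By irreducibility, $b$ kills $W_k$ whenever $k-1>rC$. The remaining $W_k$ are finite in number and $\Omega$ has infinite rank over $\zp$, so they are all killed by some $b'\neq0$. Thus $bb'$ kills every $W_k$.

The matrix coefficients of the $W_k$ span the regular functions on $\PGL_2$, and these are dense in the continuous functions on $K_2$. So the measure $bb'$ is zero. This is impossible in the domain $\Omega$.
\end{proof}

\begin{Prop}\label{PropLevel}
Let $t\in R$ be non-zero. There are $O(p^{n/2})$ newforms $f$ of class $a$, weight $2$ and level dividing $p^n$ such that $x_f(t)=0$.
\end{Prop}

\begin{proof}
Let $M_m$ be the localization of $H_1(\bar Y_m,\zp)$ at the Hecke eigensystem of class $a$. Let $\mathbf T_m$ be the algebra generated on it by the $T_\ell$ for $\ell\neq p$. This algebra is reduced and finite flat over $\zp$, and its points are the newforms $f$ of weight $2$ and class $a$ with $\pi_{f,p}^{K_m}\neq0$. By proposition \ref{PropFamily}, the product of the $x_f$ is a homomorphism $R\to\mathbf T_m$ sending $\tr\rho(\Fr_\ell)$ to $T_\ell$. These homomorphisms are compatible as $m$ varies. So $R$ acts on $M=\varprojlim M_m$, and its action commutes with that of $\Omega$. The module $N=M/tM$ is a Hecke-equivariant quotient of $\tilde H_1$.

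By \eqref{EqEmerton}, $\Hom_\Omega(N,W_k[1/p])$ is a Hecke-stable subspace of $H^1(Y_2,W_k[1/p])$. The ring $R/t$ acts on it and preserves the lattice $\Hom_\Omega(N,W_k)$. Hence every eigensystem occurring in it comes from a continuous homomorphism $R/t\to\qpbar$. If the eigensystem is that of a cusp form $f$, then $f$ has class $a$ and $x_f(t)=0$. By \eqref{EqES} and proposition \ref{PropWeight}, the dimension of this subspace is bounded independently of $k$. Lemma \ref{LemTorsion} shows that $N$ is torsion.

By a theorem of M.~Harris \cite{Har}, the $K_m$-coinvariants of a finitely generated torsion $\Omega$-module have $\zp$-rank $O(p^{2m})$. By \eqref{EqEmerton} for $k=2$, the map $M\to M_m$ has finite cokernel. So $N_{K_m}[1/p]$ surjects onto $(M_m/tM_m)[1/p]$, and
\[
2\sum_{x_f(t)=0}\dim\pi_{f,p}^{K_m}=O(p^{2m}),
\]
the sum being over forms of weight $2$ and class $a$. Take $m=\max(2,\lceil n/2\rceil)$ and apply lemma \ref{LemKirillov}.
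\end{proof}

\subsection{Even forms of class zero}
\begin{Prop}\label{PropLower}
Let $p\geq5$. For large $m$, there are $\gg_pp^{2m}$ newforms of weight $2$, level $p^{2m}$, class $0$ and root number $+1$.
\end{Prop}

\begin{proof}
Let $\sigma$ be a finite-dimensional smooth representation of $\PGL_2(\zp)$ over $\qpbar$ or $\bar{\mathbb F}_p$. The groups $H^i(\operatorname{PSL}_2(\Z),\sigma)$ carry operators $T_\ell$ for $\ell\neq p$, and vanish for $i\geq2$ because $p\geq5$. Let $h^i(\sigma)$ be the dimension of their localization at the eigensystem $T_\ell\equiv1+\ell$, and put $\nu(\sigma)=h^1(\sigma)-h^0(\sigma)$. The function $\nu$ is additive in exact sequences and is unchanged by reduction of a lattice.

For a character $\chi$ of $(\Z/p^m)^\times$, let $I_m(\chi)$ be induced from the character $\chi\otimes\chi^{-1}$ of the subgroup of matrices which are upper triangular modulo $p^m$. By Shapiro's lemma, its cohomology is that of $Y_1(p^m)$ with nebentypus $\chi^{-2}$, twisted by $\chi$. The Teichm\"uller torus acts freely on the non-zero elements of $p\Z/p^m\Z$. Inducing in two steps through the Iwahori subgroup and reducing modulo $p$, we obtain
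\[
\nu(I_m(\chi))=\nu(I_1(\chi_0))+\frac{p^{m-1}-1}{p-1}\sum_\psi\nu(I_1(\psi)).
\]
Here $\chi_0$ is the tame part of $\chi$ and $\psi$ runs over the characters of $\fp^\times$.

The $H^1$ of $I_1(\psi)$ contains an Eisenstein class with eigenvalues $\psi(\ell)+\psi^{-1}(\ell)\ell$. Its $H^0$ is zero unless $\psi^2=1$, in which case it is a line with these same eigenvalues. So $\nu(I_1(\psi))\geq0$ for every $\psi$. Moreover $\nu(I_1(\omega))\geq1$, since $\omega^2\neq1$ and $\omega(\ell)+\omega^{-1}(\ell)\ell\equiv1+\ell$. Therefore $\nu(I_m(\chi))\geq(p^{m-1}-1)/(p-1)$.

Now let $m\geq2$ and let $\chi$ be odd and primitive. Then $\chi^2$ is primitive, so the Eisenstein part of the $H^1$ of $I_m(\chi)$ has dimension $2$. The cuspidal part has two dimensions for each newform $f$ such that $\pi_{f,p}$ is a principal series $\pi(\mu,\mu^{-1})$ with $\mu|\zp^\times=\chi$. Such a form has level $p^{2m}$ and root number $-\chi(-1)=+1$. Each $\chi$ thus gives $\gg p^m$ forms of the required kind. There are $\gg p^m$ choices of $\chi$, and a form determines $\chi$ up to inversion.
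\end{proof}

\section{Proofs of the main theorems}
\begin{proof}[Proof of theorem \ref{TheoMain}]
Take $t$ as in proposition \ref{PropClassical}, and let $\Ecal$ be the set of forms of class $a$ with $x_f(t)=0$. That proposition gives assertions \ref{bound} and \ref{sign}. Assertion \ref{level} is proposition \ref{PropLevel}. Assertion \ref{weight} follows from lemma \ref{LemKirillov} and proposition \ref{PropWeight}.
\end{proof}

For a number field $F$ with $r_1$ real and $r_2$ complex places, put $\tau_F=\Ind_F^\Q1$. Then $d^-=r_2$, $d^+=r_1+r_2$, and $h(f,\tau_F)=\dim H^1_{\mathrm f}(F,V_f)$ by Shapiro's lemma. If $f$ has weight $2$, the Kummer map gives
\begin{equation}\label{EqKummer}
\rank A_f(F)\leq h(f,\tau_F)\dim A_f.
\end{equation}
We use two more known facts.
\begin{enumerate}
\item[(a)] If $p\leq7$, there is no odd irreducible representation $G\to\GL_2(\bar{\mathbb F}_p)$ \cite{Ta,Kh}. So every newform of $p$-power level has a class. All classes are regular, because $\Q(\zeta_p)$ has class number one.
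\item[(b)] The coefficient field of a newform of weight $2$ and level $p^n$ contains the real subfield of $\Q(\zeta_{p^r})$ for some $r\geq n/2-3$ \cite[Theorem 5.5]{Br}. Such a form therefore has $\gg p^{n/2}$ conjugates under $G_{\qp}$. They all have the same class, the same root number and the same abelian variety.
\end{enumerate}

\begin{proof}[Proof of theorem \ref{TheoIntro}]
By condition \ref{local}, $\tau_F$ is quadratic at $p$. The only non-trivial $\eta$ which can occur in it is the unramified one, and it occurs only when $n$ is even. In that case $\chi_\eta$ is even and unramified at $p$, so $w(f\otimes\chi_\eta)=\chi_\eta(-p^n)w(f)=w(f)$.

Apply theorem \ref{TheoMain} to $\tau_F$ and to each class. By (a), all but $O(p^{n/2})$ forms with $w(f)=+1$ satisfy $e(f,\tau_F)=0$ and $h(f,\tau_F)\leq d^-=0$. For these, $A_f(F)$ is finite by \eqref{EqKummer}. The forms for which $A_f(F)$ is infinite make up whole Galois orbits. By (b) each orbit has $\gg p^{n/2}$ elements, so the number of orbits is bounded.
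\end{proof}

\begin{proof}[Proof of corollary \ref{CorAll}]
The class $0$ is regular. As in the previous proof, $A_f(F)$ is finite for all but $O(p^{n/2})$ forms of class $0$ and root number $+1$. The first assertion follows from (b). For large even $n$, proposition \ref{PropLower} leaves $\gg p^n$ forms with $A_f(F)$ finite. The product of the distinct $A_f$ attached to them has dimension at least their number, and it is a quotient of the new part of $J_0(p^n)$.
\end{proof}

\begin{proof}[Proof of corollary \ref{CorSignature}]
Here $e(f,\tau_F)=[F:\Q]\,h(f,1)$. Outside the exceptional sets, theorem \ref{TheoMain} gives $h(f,\tau_F)\leq r_2$ if $w(f)=+1$ and $h(f,\tau_F)\leq r_1+r_2$ if $w(f)=-1$. For every $f$ of class $a$, reduction of a lattice bounds $h(f,\tau_F)$ by $\dim H^1(G_S,(\omega^a\oplus\omega^{1-a})\otimes\Ind_F^\Q\fp)$, which does not depend on $f$.

The Fricke involution of $X_0(p^j)$ has $O(p^{j/2})$ fixed points, since these are counted by class numbers of quadratic orders of discriminant $-p^j$ or $-4p^j$. Comparing its traces in levels $p^j$ and $p^{j-2}$, we find that the sum of $w(f)$ over the newforms of level $p^j$ is $O(p^{j/2})$. Such a form occurs $n-j+1$ times in level $p^n$, and $\sum_{j\leq n}(n-j+1)p^{j/2}=O(p^{n/2})$. Summing \eqref{EqKummer} gives the first assertion.

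If $F$ is a CM field, let $\tau$ be induced from the quadratic character of $F/F^+$. It is trivial on $G_{\qp}$ and has $d^+=0$. Outside the exceptional sets, $w(f)=-1$ implies $e(f,\tau)=d$, and hence $h(f,\tau)=0$. As $\tau_F=\tau_{F^+}\oplus\tau$, the second assertion follows.
\end{proof}

\begin{proof}[Proof of corollary \ref{CorWeight}]
By a theorem of K.~Kato \cite[Theorem 14.2]{Ka}, $L(f,k/2)\neq0$ implies $h(f,1)=0$. So $e(f,\tau_F)=0$, and the corollary follows from (a) and from assertions \ref{bound} and \ref{weight} of theorem \ref{TheoMain}.
\end{proof}

\end{document}
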